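# Pólya trees that learn what to borrow: oracle shrinkage and exact minimaxity in density estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a Pólya tree type prior under which the joint law of neighboring probability assignments is learned from the data. The partition tree is cut into tiles of nearly $\log n$ nodes, and nearby tiles share an unknown distribution. Under Kullback–Leibler loss, the posterior predictive density matches, with leading constant one, an oracle that knows the true density and applies the best possible rule to the tiles. No estimator can do this once the tiles have $C\log n$ nodes. We deduce that the same posterior is exactly asymptotically minimax, in the sense that its maximal risk divided by the minimax risk tends to one, on many classes at once. These include Hölder balls of order below one in every dimension, the Lipschitz, first-order Sobolev and bounded variation balls on an interval, and Besov and Triebel–Lizorkin bodies. We also show that at every smooth non-uniform density on an interval, it improves on the Pólya tree, the optional Pólya tree and the Markov adaptive Pólya tree by more than any power of $\log n$.

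## 1 Introduction

The Pólya tree (PT) of Ferguson (1974) and Lavine (1992) turns density estimation into a hierarchy of binomial experiments, one for each node of a partition tree. The unknown at a node is its probability assignment coefficient (PAC), the fraction of its mass that goes to the left child. A PT shrinks each PAC by a preset amount. The optional Pólya tree (OPT) of Wong and Ma (2010) lets the data decide where shrinkage is complete. The Markov adaptive Pólya tree (Markov-APT) of Ma (2014) links the shrinkage levels of neighboring nodes through a hidden Markov tree, as Crouse et al. (1998) did for wavelet coefficients. Its aim is to imitate an oracle who knows the right shrinkage everywhere. This raises the question of what the binomial experiments can usefully share.

Minimax rates say little about this question, since thresholding each node separately already comes within a logarithm of them. One has to compare the risks themselves. For integrated losses, such comparisons have been confined to classes described by the sizes of coefficients in one basis. On those classes it is optimal to treat one coefficient at a time (Table 1). For Hölder, Lipschitz and bounded variation balls we know of no explicit estimator that attains the minimax risk, even when the ball is given.

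| Class | Asymptotically minimax rule | Attained adaptively by |
|---|---|---|
| Sobolev ellipsoids | linear (Pinsker, 1980) | Efromovich (1985) |
| Besov bodies, Gaussian noise | coordinatewise (Donoho and Johnstone, 1998) | Zhang (2005) |
| Hölder, Lipschitz, bounded variation | no closed form known | Theorem 5 below |

*Table 1: Exact asymptotic minimaxity under integrated losses.*

The following example shows what is lost when only the amount of shrinkage is shared.

**Example 1.** Let $f(x)=x+1/2$ on $[0,1]$. A node of length $h$ centered at $x$ has PAC $1/2-h/\{8f(x)\}$. When $h\asymp n^{-1/3}$, the deviation from $1/2$ is of the size of the sampling error. A Markov-APT can infer this size from nearby nodes. However, its prior is unchanged when the two children of a node are exchanged, so it must infer the sign afresh at each of the $n^{1/3}$ nodes. Yet the signs are all equal. What the nodes have in common is a shape.

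Our goal is a prior that learns such shapes without being told what they are, and a description of how far this can go. We obtain three results.

1. A single posterior matches the best rule, of any form, that acts on blocks of nearly $\log n$ nodes and is chosen with knowledge of the density.
2. This range of borrowing is maximal up to powers of $\log\log n$.
3. It suffices to attain the minimax risk on every class that tolerates a rearrangement of its local pieces, and the classical classes listed above do.

Section 2 defines the prior and states the general theorems. Section 3 applies them in four scenarios, and Section 4 discusses their limits. All proofs are in the Supplementary Materials.

We end this introduction with the closest earlier work. Rates for PTs with known smoothness are given by Castillo (2017) and Corrêa et al. (2025). Adaptive rates for variants of the PT are given by Castillo and Mismer (2021), Castillo and Randrianarisoa (2022) and Randrianarisoa (2022). None of these results concerns the risk beyond its order.

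Our oracle is the compound decision oracle of Robbins (1951), applied to blocks. Datta (1991) approached such oracles by Bayes rules, and Zhang (2005) used them level by level for wavelets. Learning from repeated local patterns underlies the universal methods of Ziv and Lempel (1978) and Weissman et al. (2005). Lemma 3 below is a multinomial counterpart of a Gaussian regret inequality of Jiang and Zhang (2009), with a different proof. We also use the link between predictive risk and mutual information, as in Yang and Barron (1999). Finally, aggregation (Rigollet and Tsybakov, 2007) can combine given estimators at little cost. To obtain exact minimaxity in that way, one would need a minimax estimator for each class as input. Our prior refers to no class.

## 2 Method

### 2.1 Tiles on the partition tree

Let $\mathcal A^j$ be the partition of $[0,1]^d$ into $2^j$ congruent rectangles obtained by halving the coordinates in cyclic order. Its members are the *nodes* of level $j$. For a binary word $v$, let $A_v$ be the corresponding descendant of $A$.

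We observe $n$ independent draws from a distribution $Q$ with density $f$. Write $\operatorname{osc}(A)$ for the essential oscillation of $f$ on $A$, and put $N_j=n2^{-j}$. The risk and the minimax risk are
$$R_n(\hat f,f)=E\,\mathrm{KL}(f,\hat f),\qquad R_n^*(\mathcal F)=\inf_{\hat f}\sup_{f\in\mathcal F}R_n(\hat f,f),$$
where $\mathrm{KL}(f,g)=\int f\log(f/g)$.

Throughout, $n$ is large. Let $D=2^K$ be the largest power of two not exceeding $\log n/(\log\log n)^3$, and set
$$L=e^{(\log\log n)^2},\qquad j_0=\lceil\sqrt{\log n}\,\rceil,\qquad M=2^{j_0}.$$
The *tile* rooted at $A\in\mathcal A^j$ consists of $A$ and its descendants of level less than $j+K$. Its *leaves* are the $D$ descendants of level $j+K$. The PACs of the tile are equivalent to the vector $p_A$ of conditional probabilities of the leaves given $A$.

Call the nodes $B_1,\dots,B_M$ of level $j_0$ *regions*. Inside $B_i$ we root tiles at all nodes whose level $j$ satisfies
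$$j\equiv i\pmod K,\qquad j_0\le j\le\log_2(n/M).$$
This staggering ensures that any given level is far from the tile boundaries in most regions. The $g=2^{j-j_0}$ tiles rooted at level $j$ in a region $B$ form a *group* $\Gamma=(B,j)$.

### 2.2 Learned shrinkage and the tiled Pólya tree

A tile of root level $j$ can be in one of $s$ *states* $H_1,\dots,H_s$, each a distribution for $p_A$. One state is the flat Dirichlet distribution $H$, which is a PT on the tile. The others are the point masses at
$$p(a)=\frac1D\Big(1+\frac{z_a}{L\sqrt{N_j}}\Big),\qquad z\in\mathbb Z^D,\quad \sum_a z_a=0,\quad \max_a|z_a|\le L^2 .$$
The choice $z=0$ is complete shrinkage. We have $s\le(2L^2+1)^D+1=n^{o(1)}$. For a probability vector $\omega$ on the states, let
$$G_\omega=(1-n^{-2})\sum_{k=1}^s\omega_kH_k+n^{-2}H .$$

**Definition 1 (Tiled Pólya tree).** Independently for each group, draw $\omega$ uniformly from the simplex. Given $\omega$, draw the vectors $p_A$ of the group independently from $G_\omega$. Nodes above all tiles receive independent uniform PACs, and nodes below all tiles receive the PAC $1/2$.

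For a sequence $x$ of leaves, write $p(x)=\prod_l p(x_l)$ and $G(x)=\int p(x)\,G(dp)$. Let $G(\cdot\mid x)$ be the associated predictive distribution. Let $x_A$ list the leaves visited by the observations that fall in $A$.

**Lemma 1 (Posterior).** *The groups are independent a posteriori. In a group $\Gamma$, the posterior density of $\omega$ is proportional to $\prod_{A\in\Gamma}G_\omega(x_A)$. The posterior predictive density $\hat f_n$ gives the leaves of the tile at $A$ the conditional probabilities*
$$\hat p_A=E\{G_\omega(\cdot\mid x_A)\mid\text{data}\}.$$

Remark: The posterior of $\omega$ is log-concave and has dimension $n^{o(1)}$. The likelihoods of all states on all tiles take $n^{1+o(1)}$ operations to compute. All results below remain true if $\omega$ is instead set by maximum marginal likelihood, which is a concave program.

### 2.3 How much can be borrowed

Fix a group $\Gamma=(B,j)$, and let $t_\Gamma=\lfloor nQ(B)/g\rfloor$ be its average sample size per tile. Let $Y_A$ consist of $t_\Gamma$ draws from the true $p_A$. The *oracle risk* is
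$$O_\Gamma(f)=Q(B)\,\min_\phi\frac1g\sum_{A\in\Gamma}E\,\mathrm{KL}\big(p_A,\phi(Y_A)\big),\qquad \mathcal O_n(f)=\sum_\Gamma O_\Gamma(f).$$
The minimum is over all functions $\phi$. Thus the oracle may run any thresholding rule, Markov-APT or other procedure on the tiles, and tune it for each group with knowledge of $f$. The common sample size stops it from recognizing a tile by its count.

Let $f_*$ be $f$ averaged over the leaves of the deepest tiles, and define
$$U_\Gamma=g\{L^{-1}+\operatorname{osc}(B)\}+\#\{A\in\Gamma:\sqrt{N_j}\operatorname{osc}(A)>cL/2\},$$
$$V_\Gamma=\sum_{A\in\Gamma}\min\{1,N_j\operatorname{osc}(A)^2\}.$$

**Theorem 1 (Oracle inequality).** *For every $c\in(0,1)$ there is $C$ such that, for $n\ge C$, $b=(\log n)^C$ and every density with $c\le f\le1/c$,*
$$R_n(\hat f_n,f)\le\sum_\Gamma\min\Big\{O_\Gamma(f)+\frac{bU_\Gamma}{n},\ \frac{bV_\Gamma}{n}\Big\}+\mathrm{KL}(f,f_*)+\frac{bsLM}{n}.$$

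The last term is $n^{-1+o(1)}$. To read the other remainders, let $0<\alpha\le1$ and $1\le r\le2$, with $(2\alpha+1)r>2$. Let $\mathcal S=\mathcal S(\alpha,r,\Lambda,c)$ be the set of densities with $c\le f\le1/c$ and
$$\Big(2^{-j}\sum_{A\in\mathcal A^j}\operatorname{osc}(A)^r\Big)^{1/r}\le\Lambda2^{-j\alpha}\qquad\text{for all }j.$$
This condition allows jumps and spatially varying smoothness. The minimax rate on $\mathcal S$ is $\rho_n=n^{-2\alpha/(2\alpha+1)}$.

**Theorem 2 (The oracle is attained).** *For every $\mathcal S$ and every $a>0$,*
$$\sup_{f\in\mathcal S}\{R_n(\hat f_n,f)-\mathcal O_n(f)\}\le o\big(\rho_n(\log n)^{-a}\big).$$

Larger tiles give the oracle more to work with. The next theorem shows that they cannot be made much larger.

**Theorem 3 (Limit of borrowing).** *For every $\mathcal S$ there is $C_0$ with the following property. If $\mathcal O_n$ is defined with the smallest tile size $2^K\ge C_0\log n$, then*
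$$\inf_{\hat f}\sup_{f\in\mathcal S}\{R_n(\hat f,f)-\mathcal O_n(f)\}\gtrsim\rho_n/\log\log n .$$

### 2.4 Exact minimaxity

The oracle risk is a Bayes risk. Its prior is the empirical distribution of the tiles of $f$. If rearranging those tiles keeps us essentially within a class, then this Bayes risk should not exceed the minimax risk of the class. The next definition makes the condition precise.

**Definition 2 (Shuffling).** A class $\mathcal F$ *can be shuffled* if for all $\varepsilon,\delta\in(0,1/2)$ there are integers $w$ and $\bar\jmath$ with the following property. Take $f\in\mathcal F$, a level $j_0\ge\bar\jmath$, and a level $j_B\ge j_0$ for each $B\in\mathcal A^{j_0}$. One can discard nodes $B$ of total volume at most $\delta$, and choose for each remaining $B$ a set $\mathcal C_B$ of at least $(1-\delta)2^w$ words of length $w$, so that the following holds. For every family $\sigma$ of permutations $\sigma_B$ of the level-$j_B$ nodes in the remaining $B$, there is a density $f^\sigma$ such that

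- (i) $(1-\varepsilon)f^\sigma+\varepsilon\in\mathcal F$;
- (ii) $|f^\sigma-f|\le\delta$;
- (iii) for every such node $A$ and every $v\in\mathcal C_B$, the restriction of $f^\sigma$ to $A_v$ is proportional to the translate of $f$ from $\sigma_B(A)_v$.

**Theorem 4 (Exact minimaxity).** *If $\mathcal F\subset\mathcal S$ can be shuffled, then*
$$\sup_{f\in\mathcal F}R_n(\hat f_n,f)=R_n^*(\mathcal F)+o(\rho_n).$$

Remark: The proof never identifies a least favorable prior or evaluates $R_n^*(\mathcal F)$. Each density supplies its own competing prior.

## 3 Performance evaluation in density estimation

We consider four scenarios. All densities satisfy $f\ge c$, where $0<c<1$, and $\Lambda>0$ is arbitrary.

- *Scenario 1: Rough global structure.* For any $d$ and $0<\beta<1$, take the Hölder ball $|f(x)-f(y)|\le\Lambda|x-y|^\beta$. Here $\alpha=\beta/d$.

- *Scenario 2: Kinks and sharp boundaries.* For $d=1$, take one of the following: the ball $\|f'\|_q\le\Lambda$ with $1<q\le\infty$; the densities of total variation at most $\Lambda$; or the non-increasing densities bounded by some $c'>1$. The case $q=\infty$ is the Lipschitz ball. Here $\alpha=1$.

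- *Scenario 3: Spiky local structures.* For any $d$, let $h_j$ be the function that equals, on each $A\in\mathcal A^j$, the difference between the means of $f$ on the two children of $A$. For $1/q<\alpha\le1$ and $1\le q'\le\infty$, take the Besov body or the Triebel–Lizorkin body,
$$\big\|(2^{j\alpha}\|h_j\|_{L^q})_j\big\|_{\ell^{q'}}\le\Lambda\qquad\text{or}\qquad\big\|\,\|(2^{j\alpha}h_j)_j\|_{\ell^{q'}}\big\|_{L^q}\le\Lambda .$$

**Theorem 5 (Simultaneous exact adaptation).** *For every class $\mathcal F$ in Scenarios 1–3,*
$$\lim_{n\to\infty}\frac{\sup_{f\in\mathcal F}R_n(\hat f_n,f)}{R_n^*(\mathcal F)}=1 .$$

In a given dimension the prior is the same in all these cases. Knowing the type of class, its smoothness and its radius is therefore worth nothing to first order.

- *Scenario 4: Smooth global structure.* Let $d=1$, and let $f$ be a fixed non-uniform density with two continuous derivatives on $[0,1]$.

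Call an estimator *symmetric* if it is equivariant under exchanging the two children of any node. This covers the predictive densities of the PT, the OPT and the Markov-APT when they are centered at the uniform distribution and their hyperparameters depend only on the level. The hyperparameters may be chosen with knowledge of $f$.

**Theorem 6 (Gain over symmetric methods).** *In Scenario 4, every sequence of symmetric estimators has risk $\gtrsim n^{-2/3}$, whereas $R_n(\hat f_n,f)=o(n^{-2/3}(\log n)^{-a})$ for every $a>0$.*

## 4 Discussion

Our results describe what the binomial experiments of a Pólya tree can share. Arbitrary patterns on slightly fewer than $\log n$ nodes can be learned at negligible cost, and arbitrary patterns on $C\log n$ nodes cannot. For classes that can be shuffled, the learnable patterns contain everything needed for minimaxity.

The results have limits. The prior depends on $n$, and the densities are bounded above and below. Exact minimaxity is proved only up to smoothness one, and the Lipschitz ball is covered only for $d=1$. We attain the minimax risks without computing them. The tile size grows very slowly, so the theory is asymptotic and makes no claim about moderate samples. A natural next step is to replace the grid of states by a small learned dictionary, and the histogram pieces by polynomials.

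## Supplementary Materials

### S1. Technical proofs

Constants depend only on $c$, or on the class under discussion. The letter $b$ denotes a quantity bounded by a fixed power of $\log n$, and may change between occurrences. For every $\kappa>0$, each power of $\log n$ is $o(L^\kappa)$ and each power of $L$ is $o(M^\kappa)$.

**Proof of Lemma 1.** The likelihood is a product of one factor for each node above the tiles and one factor $p_A(x_A)$ for each tile. The prior independence is therefore preserved. A path down the tree meets each group at most once. Hence the posterior mean of the product of conditional probabilities along the path is the product of their posterior means. ∎

We next study a single tile. A true tile vector satisfies $c^2\le Dp(a)\le c^{-2}$. For a prior $G$, let $G^t$ be the induced law of $t$ draws. For $X^t\sim p^t$, put
$$\ell_t(G,p)=E\,\mathrm{KL}\big(p,G(\cdot\mid X^t)\big),\qquad\text{so that}\qquad\sum_{u<t}\ell_u(G,p)=\mathrm{KL}(p^t,G^t).$$
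Call $G$ *adequate* for $p$ if, for all $x$ of length at most $3n$,
$$G(x)\ge e^{-\log^2n}p(x)\qquad\text{and}\qquad G(a\mid x)\ge1/(4n).$$
For $x$ of length $t$, the flat Dirichlet satisfies $H(x)\ge(t+1)^{-D}\max_pp(x)$ and $H(a\mid x)\ge1/(t+D)$. Hence
$$G_\omega(x)\ge e^{-\log^2n}\max_pp(x),\tag{S1}$$
and $G_\omega$ is adequate for every $p$. The empirical distribution of at most $n$ true tile vectors is adequate for each of them.

**Lemma 2.** *Let $G$ be adequate for a true tile vector $p$, let $\sqrt M\le t\le2n$, and let $\Delta$ be the forward difference in $t$. Then*
$$|\Delta^k\ell_t(G,p)|\le(b/t)^{k+1},\qquad0\le k\le k_0:=\lceil10\log n\rceil .$$
*Moreover, outside an event of probability $e^{-\log^4n}$, we have $\mathrm{KL}(p,G(\cdot\mid X^t))\le b/t$ for all adequate $G$ at once.*

*Proof.* Let $\bar p$ be the empirical distribution of $X^t$, and let $\nu$ be the posterior. There are at most $(t+1)^D$ possible values of $\bar p$, each of probability at most $e^{-t\mathrm{KL}(\bar p,p)}$. So $t\,\mathrm{KL}(\bar p,p)\le2\log^4n$ outside an event of probability $e^{-\log^4n}$.

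When this bound holds, adequacy gives
$$\nu\{p':t\,\mathrm{KL}(\bar p,p')>4\log^4n\}\le e^{-\log^4n}.$$
For all other $p'$, the triangle inequality for the Hellinger distance gives
$$\max_a|p'(a)/p(a)-1|\le\eta:=\sqrt{b/t}.$$
This proves the last assertion.

Let $\tilde X_1,\dots,\tilde X_{k+1}$ be fresh draws from $p$, and put $y_i=p'(\tilde X_i)/p(\tilde X_i)-1$. Then
$$\Delta^k\ell_t=\sum_{S\subset\{1,\dots,k+1\}}(-1)^{k-|S|}\,E\log\int\prod_{i\in S}(1+y_i)\,\nu(dp').$$
Each product is at most $(D/c^2)^{k+1}\le e^{\log^2n}$. By adequacy, each logarithm is $O(\log^2n)$. We may therefore discard the exceptional event and condition $\nu$ on the set where $\max_a|p'(a)/p(a)-1|\le\eta$. The total error is at most $2^{k+1}e^{-(\log^4n)/2}\le t^{-k-1}$.

For the conditioned posterior $\nu'$ and fixed $X^t$, consider
$$\Phi(z)=E_{\tilde X}\log\int\prod_{i=1}^{k+1}(1+z_iy_i)\,\nu'(dp').$$
This function is analytic and bounded by $1$ on the polydisc $|z_i|\le\varrho:=1/\{4(k+1)\eta\}$, and $\varrho\ge2$. For every $p'$, the variable $y_i$ has mean zero. Hence $\partial\Phi/\partial z_i$ vanishes whenever $z_i=0$.

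The alternating sum of $\Phi$ over $\{0,1\}^{k+1}$ collects the Taylor coefficients in which every $z_i$ appears. In each nonzero coefficient of this kind, every $z_i$ appears at least twice. By Cauchy's estimates, the sum has modulus at most
$$\Big(\sum_{i\ge2}\varrho^{-i}\Big)^{k+1}\le\{32(k+1)^2\eta^2\}^{k+1}.\qquad∎$$

**Lemma 3.** *Let $\hat G$ be the empirical distribution of at most $n$ true tile vectors $p_i$, and let $\bar\ell_t(G)$ be the average of the $\ell_t(G,p_i)$. For every $\omega$ and $2\sqrt M\le t\le n$,*
$$\bar\ell_t(G_\omega)\le\bar\ell_t(\hat G)+\frac bt\,\mathrm{KL}(\hat G^t,G_\omega^t)+n^{-3}.$$

*Proof.* Put $\delta_u=\bar\ell_u(G_\omega)-\bar\ell_u(\hat G)$. This is the expected divergence, under $\hat G^u$, between the two predictive distributions. Therefore
$$\delta_u\ge0,\qquad\sum_{u<t}\delta_u=\mathrm{KL}(\hat G^t,G_\omega^t).$$

Let $h=\lfloor t/b'\rfloor$, where $b'$ is a sufficiently large power of $\log n$. By Newton's formula and Lemma 2, the sequence $\delta_u$ differs on $[t-h,t]$ from a polynomial $P$ of degree less than $k_0$ by at most
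$$h^{k_0}\max|\Delta^{k_0}\delta|\le2^{-k_0}\le n^{-6}.$$
Markov's inequality for polynomials gives $\max|P'|\le2k_0^2\max|P|/h$ on this interval. So $|P|$ is at least half its maximum on a subinterval of length $h/(4k_0^2)$, and this length tends to infinity. Consequently
$$\max|P|\le\frac{Ck_0^2}h\sum_{u=t-h}^{t-1}|P(u)|\le\frac bt\sum_{u<t}\delta_u+n^{-5}.$$
Evaluating at $u=t$ proves the lemma. ∎

**Proof of Theorem 1.** By Lemma 1 and the chain rule, $\mathrm{KL}(f,\hat f_n)$ is the sum of three parts:

- the truncation error $\mathrm{KL}(f,f_*)$;
- the terms $Q(A)\,\mathrm{KL}(p_A,\hat p_A)$ over all tiles;
- the analogous terms for the at most $MD$ nodes above the tiles.

With $u$ observations, the uniform prior on a PAC has risk at most $1/(u+1)$. So each term of the last kind has expectation at most $1/(n+1)$. There are at most $M\log_2n$ groups. It thus suffices to bound the contribution of one group by the stated minimum plus $bsL/n$.

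Index the tiles of the group by $i$, and put $N=N_j$. Condition on their counts $n_i$. We may assume that $|n_i/\{nQ(A_i)\}-1|\le1/L$ for all $i$. Indeed, this fails with probability at most $2n\exp\{-cM/(3L^2)\}$, and the loss on a tile never exceeds $\log(4n)$. In particular $n_i\asymp N$.

We treat two choices together.

- (a) $t_i=n_i$, and $\hat G_i$ is the point mass at $p_i$.
- (b) $t_i=\min_ln_l$, and $\hat G_i=\hat G$ is the empirical distribution of all the $p_l$.

Split the data $x_i$ into its first $t_i$ terms $x_i'$ and the remainder $x_i''$. Define
$$\mathcal D(\omega)=\sum_i\mathrm{KL}(\hat G_i^{t_i},G_\omega^{t_i}),\qquad\zeta=\sum_i\frac{n_i-t_i}N,$$
$$Z_\omega=\sum_i\log\frac{\hat G_i(x_i')\,p_i(x_i'')}{G_\omega(x_i)},\qquad W_\omega=N\sum_i\mathrm{KL}\big(p_i,G_\omega(\cdot\mid x_i)\big).$$
By (S1), changing $\omega$ by $e^{-2\log^2n}$ in $\ell^1$ changes $\mathcal D$, $Z$, $W$ and $EW$ by $o(1)$. Suprema over $\omega$ may therefore be taken over a net with $e^{bs}$ points.

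*Step 1: the posterior learns the law of the tiles.* First integrate out $x_i''$. Then, in case (b), apply the arithmetic–geometric mean inequality over $i$. This gives
$$Ee^{-Z_\omega/2}\le\prod_i\sum_x\sqrt{\hat G_i^{t_i}(x)\,G_\omega^{t_i}(x)}\le e^{-\mathcal D(\omega)/b}.$$
The last step uses (S1) and the inequality
$$\mathrm{KL}(P,P')\le(2+\log\|P/P'\|_\infty)\sum(\sqrt P-\sqrt{P'})^2$$
of Birgé and Massart (1998). Summing over the net yields
$$E\sup_\omega\{\mathcal D(\omega)/b-Z_\omega/2\}\le bs.$$

Write $\langle\cdot\rangle$ for the posterior mean over $\omega$, and fix $\omega^*$. The set of vectors $(1-1/n)\omega^*+\omega'/n$ has prior probability at least $n^{-s}$. On it, $G_\omega\ge(1-1/n)G_{\omega^*}$. By Jensen's inequality,
$$\langle Z_\omega\rangle\le-\log\int e^{-Z_\omega}\,d\omega\le Z_{\omega^*}+bs,$$
where $d\omega$ is the prior. This is the only property of the posterior that we use, and it also holds for the maximum marginal likelihood estimate.

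By Lemma 2 with $k=0$, we have $EZ_{\omega^*}\le\mathcal D(\omega^*)+b\zeta$. Hence
$$E\langle\mathcal D(\omega)\rangle\le b\{\mathcal D(\omega^*)+\zeta+s\}.\tag{S2}$$

*Step 2: the loss.* Truncate each summand of $W_\omega$ to the event in Lemma 2, at negligible cost. The summands are then independent and lie in $[0,b]$. A variable $Y\in[0,b]$ satisfies $Ee^{\lambda Y}\le e^{\lambda(1+\lambda b)EY}$ for $0\le\lambda\le1/b$. Taking $\lambda=1/(bL)$ gives
$$E\sup_\omega\{W_\omega-(1+1/L)EW_\omega\}\le bsL .$$
By Lemma 2 with $k=1$, followed by Lemma 3,
$$EW_\omega\le N\sum_i\ell_{t_i}(\hat G_i,p_i)+b\{\mathcal D(\omega)+\zeta+1\}.$$
Convexity of the divergence and (S2) now give
$$E\,N\sum_i\mathrm{KL}(p_i,\hat p_i)\le(1+1/L)\,N\sum_i\ell_{t_i}(\hat G_i,p_i)+b\{\mathcal D(\omega^*)+\zeta+sL\}.\tag{S3}$$

*Step 3: choice of $\omega^*$.* In case (a), both $\zeta$ and the first term on the right of (S3) vanish. Let $\omega^*$ put all its weight on complete shrinkage. Comparing $G_{\omega^*}$ with each of its two components gives $\mathcal D(\omega^*)\le bV_\Gamma+1$. Since $Q(A_i)\asymp N/n$, this proves the second bound in the minimum.

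In case (b), assign a state to each tile as follows. If $\sqrt N\operatorname{osc}(A_i)\le cL/2$, choose a grid point within one mesh of $p_i$ in every coordinate. The divergence from $p_i^{t_i}$ to the law of $t_i$ draws under this state is $O(L^{-2})$. Otherwise choose $H$, for which that divergence is at most $b$.

Let $\omega^*$ be the frequencies of these states. Joint convexity of the divergence gives $\mathcal D(\omega^*)\le bU_\Gamma+1$.

The ratios $n_i/t_i$, $t_i/t_\Gamma$ and $gQ(A_i)/Q(B)$ all equal $1+O(L^{-1}+\operatorname{osc}(B))$. So $\zeta\lesssim U_\Gamma$. By Lemma 2, we may also replace $t_i$ by $t_\Gamma$, drop the factor $1+1/L$, and replace the weights $Q(A_i)$ by $Q(B)/g$. The total cost in the risk is $bU_\Gamma/n$.

Finally, $O_\Gamma(f)=Q(B)\bar\ell_{t_\Gamma}(\hat G)$, because the best rule $\phi$ is the predictive distribution under $\hat G$. This proves the first bound. ∎

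From now on, let
$$m=n^{1/(2\alpha+1)}=n\rho_n,\qquad j_*=\lfloor\log_2m\rfloor,\qquad\chi_j=(m/2^j)^{(2\alpha+1)r/2}.$$
For $f\in\mathcal S$,
$$\sum_{A\in\mathcal A^j}\{\sqrt{N_j}\operatorname{osc}(A)\}^r\lesssim2^j\chi_j.\tag{S4}$$

**Proof of Theorem 2.** By (S4), the $V_\Gamma$ of root level $j$ sum to at most
$$C2^j\min(1,\chi_j)\lesssim m2^{-\kappa|j-j_*|}$$
for some $\kappa>0$, since $(2\alpha+1)r>2$. Use this bound in Theorem 1 when $|j-j_*|>\frac14\log_2L$. These levels contribute at most $bL^{-\kappa/4}\rho_n$.

At each remaining level, (S4) and Markov's inequality show that the $U_\Gamma$ sum to at most
$$C2^j\big(L^{-1}+M^{-\alpha}+\chi_jL^{-r}\big)\lesssim mL^{-3/4}.$$
Here we used $\alpha\le1\le r$.

Lastly, $\mathrm{KL}(f,f_*)\lesssim(n/M)^{-\alpha r}$. This is smaller than $\rho_n$ by a power of $n$, and so is $bsLM/n$. ∎

We shall use the following standard facts. Let a parameter $U$ be random, and let the observations be i.i.d. given $U$. Then:

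- the Bayes predictive risk after $t$ observations is $I(U;X_{t+1}\mid X^t)$;
- these risks are non-increasing in $t$, and their partial sums are the mutual informations $I(U;X^t)$;
- $I(U;X^t)$ is at most the average divergence from the law of $X^t$ given $U$ to any fixed law.

Write $I_\Gamma(t)$ for the mutual information between a uniformly chosen tile of $\Gamma$ and $t$ draws from it. For $0<\varepsilon\le1$, the first two facts give
$$O_\Gamma(f)\le(1+o(1))\,\frac g{\varepsilon n}\big\{I_\Gamma(t_\Gamma)-I_\Gamma(\lfloor(1-\varepsilon)t_\Gamma\rfloor)\big\}.\tag{S5}$$

**Proof of Theorem 3.** Consider the regions in which $j_*$ is the last level of a tile. Their total volume is of order $1/K$. On the two children of each level-$j_*$ node in these regions, set $f=1\pm a_02^{-j_*\alpha}$, with either orientation. Set $f=1$ elsewhere. For a small constant $a_0$, all these densities lie in $\mathcal S$.

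Assouad's lemma (Tsybakov, 2009, Chapter 2) shows that every estimator has risk $\gtrsim\rho_n/K$ at one of them. On the other hand, only the groups containing the perturbed nodes have nonzero oracle risk. They contain $O(m/(K2^K))$ tiles. Since $I_\Gamma(t)\le\log g\le\log n$, inequality (S5) with $\varepsilon=1$ gives
$$\mathcal O_n(f)\lesssim\rho_n\log n/(K2^K).$$
Take $C_0$ large and note that $K\asymp\log\log n$. ∎

The proof of Theorem 4 needs a bound on the information carried by a small set of nodes. Put $\lambda_j=\frac12\,4^{-(j-j_*)_+}$, and for $A\in\mathcal A^j$ let
$$e(A)=\lambda_j+\{1+(j-j_*)_+\}\log\{1+N_j\operatorname{osc}(A)^2\}.$$
Let $\pi_j$ be the prior on a PAC that gives mass $\lambda_j/(4k^2)$ to each point $1/2+k/\sqrt{N_j}$ in $(0,1)$, for integers $k\ne0$, and puts the remaining mass on $1/2$.

**Lemma 4.** *Let $f\in\mathcal S$.*

*(a) Suppose that the number of points entering $A\in\mathcal A^j$ has mean $O(N_j)$ and is independent of the left–right choices at $A$. Then the expected log ratio of the true probability of these choices to their marginal probability under $\pi_j$ is at most $Ce(A)$.*

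*(b) We have $\sum_Ae(A)\lesssim m$. If a set $\mathcal N$ contains at most a fraction $3\delta$ of the nodes at each level within $\sqrt K$ of $j_*$, then*
$$\sum_{A\in\mathcal N}e(A)\le\{\xi(\delta)+o(1)\}m,$$
*where $\xi(\delta)\to0$ as $\delta\to0$. The bounds are uniform over $\mathcal S$.*

*Proof.* (a) Round the true PAC $\theta$ toward $1/2$ to a grid point $\theta'$. The expected log ratio is at most
$$-\log\pi_j(\{\theta'\})+CN_j(\theta-\theta')^2.$$
Since $|\theta-1/2|\lesssim\operatorname{osc}(A)$, both terms are $O(e(A))$.

(b) We have $\log(1+y^2)\le2\log(1+y^r)$. By Jensen's inequality and (S4), a fraction at most $\delta'$ of level $j$ contributes at most
$$2^j\Big[\delta'\lambda_j+2\{1+(j-j_*)_+\}\,\delta'\log(1+C\chi_j/\delta')\Big].$$
For $\delta'=1$, this is $O(m2^{-\kappa|j-j_*|})$ for some $\kappa>0$. For fixed $j-j_*$, its ratio to $m$ tends to zero with $\delta'$. Dominated convergence proves (b). ∎

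**Proof of Theorem 4.** By Theorem 2, it suffices to show that
$$\sup_{f\in\mathcal F}\mathcal O_n(f)\le R_n^*(\mathcal F)+o(\rho_n).$$
To bound $I_\Gamma$, compare with the law that uses the priors $\pi_j$ independently at all nodes. Then (S5) with $\varepsilon=1$ and Lemma 4(a) give
$$O_\Gamma(f)\lesssim\frac1n\sum_{A\text{ in a tile of }\Gamma}e(A).\tag{S6}$$
In particular $\mathcal O_n(f)\lesssim\rho_n$, and hence $R_n^*(\mathcal F)\lesssim\rho_n$.

*Step 1: a prior built from $f$.* Fix $f\in\mathcal F$ and small $\varepsilon,\delta>0$. Apply Definition 2 with $2\varepsilon$ and $\delta$, taking $j_B$ to be the root level in region $B$ with $j_B\le j_*<j_B+K$. Call $B$ *good* if it is not discarded, $\operatorname{osc}(B)\le\delta$, and
$$j_B+w+\sqrt K<j_*<j_B+K-\sqrt K .$$
Because of the staggering and the definition of $\mathcal S$, the good regions have total volume at least $1-2\delta$ for large $n$. We also call their groups $(B,j_B)$ good, and write $g_B$ for the sizes of these groups. Then $\sum_Bg_B=o(m)$.

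In a tile of a good group, with root $A$, call the nodes $A_v$ with $v\in\mathcal C_B$ *retained*. Let $\mathcal N$ be the set of all nodes of the tree, except the retained nodes and their descendants within the same tile. Lemma 4(b) applies to $\mathcal N$. By (S6), the groups that are not good contribute at most $C\{\xi(\delta)+o(1)\}\rho_n$ to $\mathcal O_n(f)$.

Let the $\sigma_B$ be independent uniform permutations in the good regions, and the identity elsewhere. By (i) and (ii) of Definition 2, all the $f^\sigma$ lie in a fixed enlargement of $\mathcal S$. So Lemma 4 applies to them as well. For $1/2\le\tau\le1$, define
$$T(\tau)=\sum_{\Gamma\text{ good}}g_B\,I_\Gamma(\lfloor\tau t_\Gamma\rfloor),\qquad S(\tau)=I(\sigma;X_1,\dots,X_{\lfloor\tau n\rfloor}),$$
where the $X_l$ are drawn from $f^\sigma$.

*Step 2: the two informations agree.* We claim that
$$|T(\tau)-S(\tau)|\le C\{\delta+\xi(\delta)+o(1)\}m.\tag{S7}$$
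We compare both quantities with a third. Put $n_B=nQ(B)2^{-w}/g_B$, which is at least a fixed positive power of $n$. Choose a tile of a good group uniformly, and observe $\lfloor\tau n_B\rfloor$ leaves drawn conditionally from each of its retained nodes. Let $J_B(\tau)$ be the information that these observations carry about the tile, and let $J=\sum_Bg_BJ_B$.

Lemma 4 gives $J(2)\lesssim m$. Mutual information is concave in the number of conditionally i.i.d. rounds of observation. Hence
$$J(\tau')-J(\tau)\le C(\tau'-\tau)m+o(m),\qquad1/3\le\tau\le\tau'\le2.\tag{S8}$$

Now consider either one experiment in the sum $T(\tau)$, with $U$ the chosen tile, or the experiment defining $S(\tau)$, with $U=\sigma$. Attach to each retained node of the experiment an infinite sequence of leaves, drawn from its conditional distribution given $U$. Let the points entering that node use the sequence in order. Let $Y(\tau)$ consist of the first $\lfloor\tau n_B\rfloor$ terms of all these sequences.

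Given $U$, the numbers of points entering the retained nodes are independent of the sequences. By (ii), the bound $\operatorname{osc}(B)\le\delta$ and Chernoff's inequality, these numbers all lie between $\lfloor\tau_-n_B\rfloor$ and $\lfloor\tau_+n_B\rfloor$, where $\tau_\pm=\tau(1\pm C\delta)$. The exceptional event has probability at most $e^{-n^\kappa}$ for some $\kappa>0$. Since $U$ has entropy at most $n\log n$, this event contributes negligibly to the following two bounds.

First, outside the exceptional event the data determine $Y(\tau_-)$. So the information in the data is at least $I(U;Y(\tau_-))$.

Second, compare the law of the data given $U$ with the following fixed law. It uses the priors $\pi_j$ independently at the nodes in $\mathcal N$, and the mixture over $U$ for the attached sequences. The likelihood ratio factorizes accordingly.

- By Lemma 4(a), a node $A\in\mathcal N$ contributes at most $Ce(A)$ to the divergence.
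- Given the counts, the contribution of the sequences is a divergence that increases with the counts. Its average is therefore at most $I(U;Y(\tau_+))$.

For $S(\tau)$, we apply this bound to the data recorded to a finite depth and let the depth tend to infinity.

For a single tile, $I(U;Y(\tau))=J_B(\tau)$ by definition. For $U=\sigma$, use (iii). The data from each tile position then have the same marginal law as the data from a uniformly chosen tile. The mixture over permutations of $g$ tiles is at most $g^g/g!\le e^g$ times the product of these marginals. It follows that
$$J(\tau)-\sum_Bg_B\le I(\sigma;Y(\tau))\le J(\tau).$$
Together with Lemma 4(b) and (S8), these bounds show that $T(\tau)$ and $S(\tau)$ are each within $C\{\delta+\xi(\delta)+o(1)\}m$ of $J(\tau)$. This proves (S7).

*Step 3: comparison with the minimax risk.* Let $R'$ be the Bayes risk for estimating $f^\sigma$ from $n'=\lfloor(1-\varepsilon)n\rfloor$ observations. Then $S(1)-S(1-\varepsilon)\le(\varepsilon n+1)R'$. By (S5) and (S7),
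$$\mathcal O_n(f)\le(1+o(1))R'+\frac C\varepsilon\{\delta+\xi(\delta)+o(1)\}\rho_n.\tag{S9}$$

To bound $R'$, put $\tilde f=(1-2\varepsilon)f^\sigma+2\varepsilon$, which belongs to $\mathcal F$. By mixing in uniform points, we can simulate $n$ draws from $\tilde f$ using $n'$ draws from $f^\sigma$, except with exponentially small probability. In the exceptional case we output the uniform density. Otherwise, apply to the simulated sample an estimator $\check f$ whose maximal risk on $\mathcal F$ is at most $R_n^*(\mathcal F)+1/n$.

We have $\tilde f\ge c_1:=(1-2\varepsilon)c/2+2\varepsilon$. Let $\bar f=\max(c_1,\lambda\check f)$, with $\lambda>0$ chosen so that $\bar f$ is a density. Then
$$\int(\tilde f-\bar f)\log\{\bar f/(\lambda\check f)\}\ge0,$$
and this implies $\mathrm{KL}(\tilde f,\bar f)\le\mathrm{KL}(\tilde f,\check f)$.

Output $\hat f=(\bar f-2\varepsilon)/(1-2\varepsilon)$, which is at least $c/2$. A change of variable in the identity
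$$y\log(y/z)-y+z=\int_z^y(y-u)\,du/u$$
gives $\mathrm{KL}(f^\sigma,\hat f)\le(1+C\varepsilon)\,\mathrm{KL}(\tilde f,\bar f)$. Hence
$$R'\le(1+C\varepsilon)R_n^*(\mathcal F)+O(1/n).$$
Insert this in (S9). All bounds are uniform in $f$. Let $n\to\infty$, then $\delta\to0$, and finally $\varepsilon\to0$. ∎

**Proof of Theorem 5.** For each class, Assouad's lemma gives $R_n^*(\mathcal F)\gtrsim\rho_n$, since the divergence dominates the squared Hellinger distance. See Tsybakov (2009), and Birgé (1987) for the monotone class. It remains to check the hypotheses of Theorem 4.

Each class is uniformly bounded and is contained in some $\mathcal S$. Take $r=2$ in Scenario 1 and $r=1$ in Scenario 2. In Scenario 3 take $r=\min(q,2)$. There, the $L^q$ average of the oscillations at level $j$ is at most
$$C\sum_{i\ge j}2^{(i-j)/q}\|h_i\|_q\lesssim2^{-j\alpha}.$$

Fix $\eta$ much smaller than $\varepsilon$ and $\delta$. We construct densities $f^\sigma$ that satisfy (iii), lie within $O(\eta)$ of $f$, and obey the constraints of $\mathcal F$ up to factors $1+O(\eta)$. Since $c<1<c'$, mixing with the uniform density as in (i) then restores the constraints. For $x$ in a level-$j_B$ node $A$, write $x'$ for its translate in $\sigma_B(A)$.

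*Scenario 3.* Take $w=0$. On $A$, let $f^\sigma(x)$ be $f(x')$ times the ratio of the mean of $f$ on $B$ to its mean on $\sigma_B(A)$. Since $\operatorname{osc}(B)\lesssim2^{-j_0(\alpha-1/q)}$, this ratio is $1+O(\eta)$ when $\bar\jmath$ is large.

The functions $h_j$ with $j<j_0$ are unchanged, and they are constant on $B$. Those with $j_0\le j<j_B$ vanish on $B$. The others undergo one common rearrangement of $B$ and are multiplied by $1+O(\eta)$. Both norms therefore grow by at most this factor.

*Scenario 2.* Take $w=0$, and take $f$ right-continuous. Discard the regions on which the measure $d\log f$ has total variation above $\eta$. There are $O(1/\eta)$ of these, so their volume is small when $\bar\jmath$ is large.

In each remaining region, permute the restrictions of $d\log f$ to the level-$j_B$ intervals, taken open on the left and closed on the right. Integrate from $0$, exponentiate and normalize. Before normalization, the values at the region boundaries are unchanged, so $f^\sigma/f=1+O(\eta)$. The measure $df^\sigma$ is a rearrangement of $df$ multiplied by $1+O(\eta)$. This controls its $L^q$ norm, its total variation and its sign.

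*Scenario 1.* Recall McShane's theorem: a real function on a subset of $\mathbb R^d$ extends to $\mathbb R^d$ with the same Hölder constant and the same bounds. Extend $f$ in this way. Let $f_\varrho$ be its convolution with a smooth probability kernel supported in the ball of radius $\varrho$. Then $|f-f_\varrho|\le\Lambda\varrho^\beta$. Also, $f_\varrho$ has Hölder constant $\Lambda$ and Lipschitz constant $O(\varrho^{\beta-1})$.

An increment of $f-f_\varrho$ over a distance $t$ is thus at most
$$\Lambda t^\beta\min\{1+C(t/\varrho)^{1-\beta},\ 2(\varrho/t)^\beta\}.$$
The positive excess of this minimum over $1$ has a bounded sum along any dyadic sequence of $\varrho$. Let $h$ be the diameter of the level-$j_B$ nodes in $B$, and put
$$u=\frac1k\sum_{i=1}^kf_{2^{-i}\vartheta h}.$$
For a large fixed $k$, the function $f-u$ has Hölder constant $(1+\eta)\Lambda$, and $|f-u|\le\Lambda(\vartheta h)^\beta$. Fix $\varrho$ with $\Lambda\varrho^\beta\le\eta$.

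Divide each level-$j_B$ node into congruent cells of diameter $l$, by descending a fixed number of levels. Keep the points that are at least $\eta l$ from the boundary of their cell and at least $\eta h$ from the boundary of their node. For a large fixed $w$, the kept set contains a fraction $1-O(\eta)$ of the nodes $A_v$. These define $\mathcal C_B$. For a kept point $x$ whose cell has center $x_0$, put
$$f^\circ(x)=\frac{f_\varrho(x)f(x')}{u(x')},\qquad f^\sigma(x)=\frac{f_\varrho(x_0)f(x')}{u(x_0')}.$$

Write $f^\circ=f_\varrho+E$, where
$$E(x)=\frac{f_\varrho(x)}{u(x')}\,(f-u)(x').$$
For large $\bar\jmath$, the first factor is $1+O(\eta)$, and it has a bounded Hölder constant on each node. The second factor tends uniformly to zero as $\bar\jmath\to\infty$. So $E$ has Hölder constant $(1+O(\eta))\Lambda$ within each node. Kept points in different nodes are at least $\eta h$ apart, for the larger of the two values of $h$. The same constant therefore holds across nodes if $\vartheta$ is small.

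At distances below a fixed threshold, the Hölder quotient of $f_\varrho$ is at most $\eta$. At distances above it, the quotient of $E$ is at most $\eta$ when $\bar\jmath$ is large. Hence $f^\circ$ has Hölder constant $(1+O(\eta))\Lambda$ on the kept set.

Finally,
$$|f^\sigma-f^\circ|\lesssim l\,(2^{-k}\vartheta h)^{\beta-1},$$
and this is at most $\eta(\eta l)^\beta$ if $l/h$ is small. Kept points in different cells are at least $\eta l$ apart. Within a cell, $f^\sigma$ is $1+O(\eta)$ times a translate of $f$. So $f^\sigma$ satisfies (iii) and has Hölder constant $(1+O(\eta))\Lambda$ on the kept set. Extend it by McShane's theorem and normalize. The result lies within $O(\eta)$ of $f$, because every point is close to the kept set. ∎

**Proof of Theorem 6.** Choose an interval on which $|f'|$ is bounded away from zero, and a level $j$ with $2^j\asymp n^{1/3}$. For each level-$j$ node in the interval, either exchange its two children or leave them in place. A symmetric estimator has the same risk at all the resulting densities.

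One exchange moves the density by a squared Hellinger distance of order $2^{-3j}$. If $2^jn^{-1/3}$ is large enough, Assouad's lemma bounds the common risk below by a constant multiple of $2^j\cdot2^{-3j}\asymp n^{-2/3}$.

For the upper bound, note that $(\log f)'$ is Lipschitz. So the vectors $p_A$ in a group of root level $j$ agree up to factors $1+O(2^{-j}/M)$. A constant rule $\phi$ then gives $O_\Gamma(f)\lesssim Q(B)4^{-j}M^{-2}$. Lemma 2 gives $O_\Gamma(f)\le Q(B)\,b/N_j$. Hence
$$\mathcal O_n(f)\le b\sum_j\min\{4^{-j}M^{-2},\ 2^j/n\}\le b\,(nM)^{-2/3}.$$
Theorem 2 with $\alpha=1$ completes the proof. ∎
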